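\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\W}{{\mathcal W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Aubry's completeness conjecture in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the two-dimensional version of Aubry's completeness conjecture for typical Lagrangians. After adding almost any potential, or a generic one, to a periodic variational problem on $\R^2$, almost every cohomology class has either a rational slope or a minimal foliation.
\end{abstract}
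\maketitle

\section{Introduction}

A surface in a periodic three-dimensional medium can be modelled by a function $u\colon\R^2\to\R$ with energy
\[
\int_{\R^2}L(x,u,\nabla u)\,dx .
\]
The ground states of this energy are described by the theory of Moser \cite{Moser} and Bangert \cite{Bangert89}. They tend to lock on rational slopes. We want to know how much of the parameter space the locked states occupy.

Throughout, the Lagrangian $L(x,u,p)$, defined on $\R^2\times\R\times\R^2$, satisfies Moser's conditions:
\begin{itemize}
\item (H1) : $L$ is of class $C^{2,\gamma}$ for some $0<\gamma<1$.
\item (H2) : $L$ is $\Z^3$-periodic in $(x,u)$.
\item (H3) : $\delta I\le L_{pp}\le\delta^{-1}I$ for some $\delta>0$.
\item (H4) : $|L_{px}|+|L_{pu}|\le C(1+|p|)$ and $|L_{xx}|+|L_{xu}|+|L_{uu}|\le C(1+|p|^2)$.
\end{itemize}
A \emph{potential} is a function $f\in C^{2,\gamma}(\T^3)$ of $(x,u)$. The conditions above are preserved when $f$ is added to $L$. A good example is $L=\frac12|p|^2+f(x,u)$.

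We say that $v\colon\R^2\to\R$ \emph{has slope} $\rho$ if $v$ is Lipschitz and $v-\rho\cdot x$ is bounded. An \emph{$(L,\rho)$-minimizer} is a function $u$ of slope $\rho$ with two properties: no compactly supported variation lowers its energy, and each translate $u(\cdot+k)+j$, $(k,j)\in\Z^2\times\Z$, is everywhere above $u$, everywhere below $u$, or equal to $u$. When $\rho\in\Q^2$, we call $u$ \emph{periodic} if it equals all its translates with $k\cdot\rho+j=0$. We shall use the following facts.

\begin{theorem}[\cite{Moser}, see also \cite{Bangert89}]\label{Moser}
\
\begin{itemize}
\item For every $\rho$ there are $(L,\rho)$-minimizers, and periodic ones if $\rho\in\Q^2$. They satisfy $\|u-u(0)-\rho\cdot x\|_{C^2(\R^2)}\le C$. The constant is uniform when $\rho$ is bounded and $L$ is perturbed by a bounded set of potentials. Locally uniform limits of minimizers are minimizers for the limiting Lagrangian and slope.
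\item If $u\le u'$ are $(L,\rho)$-minimizers, then $\eta=u'-u$ satisfies
\begin{equation}\label{Harnack}
|\nabla\eta|\le C\eta,\qquad\hbox{hence}\qquad \eta(x)\le C\int_{B(x,1)}\eta .
\end{equation}
\item If $\rho\notin\Q^2$, there is a family $(u_\theta)_{\theta\in\R}$ of $(L,\rho)$-minimizers, strictly increasing and left continuous in $\theta$, such that
\begin{equation}\label{equivariance}
u_\theta(x+k)+j=u_{\theta+k\cdot\rho+j}(x)\qquad\forall (k,j)\in\Z^2\times\Z .
\end{equation}
\end{itemize}
\end{theorem}

We call the $u_\theta$ the \emph{leaves} of slope $\rho$. If they depend continuously on $\theta$, their graphs foliate $\R^3$; otherwise they leave \emph{gaps}. In general, we call a slope $\rho$ \emph{foliated} if $\R^3$ has a $\Z^3$-invariant foliation by graphs of $(L,\rho)$-minimizers.

\begin{theorem}[\cite{Senn91}]\label{Senn}
If $u$ is an $(L,\rho)$-minimizer, the average of $L(x,u,\nabla u)$ over $B(0,R)$ converges, as $R\to\infty$, to a number $\beta_L(\rho)$ which does not depend on $u$. The function $\beta_L$ is strictly convex and superlinear.
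\end{theorem}

Let $\alpha_L$ be the Legendre transform of $\beta_L$; we drop the index when there is no ambiguity. The function $\alpha$ is $C^1$, and $\alpha'(c)$ is the slope selected by the class $c\in\R^2$. The convex set
\[
D_\rho=\{c\ \colon\ \alpha'(c)=\rho\}=\partial\beta(\rho)
\]
is the \emph{flat} of slope $\rho$. By \cite{Senn95}, it has positive area exactly when $\rho$ is rational and the periodic minimizers do not foliate. Thus $\alpha'$ is a two-dimensional devil's staircase. In physical terms, the graph of $\alpha$ is the equilibrium shape of a crystal, and the flats of positive area are its facets \cite{Senn98}.

For chains of atoms, Aubry \cite{Aubry} conjectured that the staircase is \emph{complete} in the pinned regime, meaning that its steps fill a set of full measure. The same question for surfaces reads: \textit{where there is no foliation, do the facets make up almost all of the crystal?}

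\begin{definition}
The staircase of $L$ is \emph{complete} if, for Lebesgue almost every $c\in\R^2$, the slope $\alpha_L'(c)$ is rational or foliated.
\end{definition}

Let $(e_m)$ be the real trigonometric basis on $\T^3$. A \emph{random potential} is a series $f=\sum\lambda_me_m$, almost surely convergent in $C^{2,\gamma}$, whose coefficients are independent and have absolutely continuous laws. The coefficients may decay as fast as we like, so $f$ may be small and real analytic. Our result is the following.

\begin{theorem}\label{main}
Let $L$ be any Lagrangian satisfying (H1-4). Then the staircase of $L+f$ is complete
\begin{itemize}
\item almost surely, if $f$ is a random potential;
\item for every $f$ in a residual subset of $C^\infty(\T^3)$.
\end{itemize}
\end{theorem}

The first point implies that completeness is prevalent in the sense of \cite{HSY}. The second says that it is generic in the sense of Ma\~n\'e \cite{Mane96}. Since the boundary of a convex set is negligible, we get at once:

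\begin{corollary}
Let $f$ be as in Theorem \ref{main}, and let $\Omega$ be a Borel set of slopes, none of which is foliated for $L+f$. Then, for the Lagrangian $L+f$,
\[
\big|\{c\ \colon\ \alpha'(c)\in\Omega\}\big|=\sum_{\rho\in\Omega\cap\Q^2}|D_\rho| ,
\]
and $\alpha''=0$ almost everywhere on the set on the left.
\end{corollary}

Both alternatives in the definition occur robustly. Diophantine foliations survive small smooth perturbations \cite{Moser88}, while large potentials can destroy all foliations with slope in a given ball \cite{Bangert87}.

The closest earlier result is due to Bessi and Massart \cite{BM}: in every dimension, for a generic Lagrangian, $\alpha'$ is rational on an open dense set. This gives no information on the measure of the complement. For twist maps, Shi and Xue \cite{SX} have recently proved Aubry's conjecture under the assumption that the minimal configurations are uniformly hyperbolic. For interfaces, the flats of the stable norm are described in \cite{CGN}. We know of no earlier completeness theorem for Moser's problem in more than one variable, and we assume no hyperbolicity. We do not prove completeness for every $L$, nor in three or more variables; the remark closing Section \ref{gap} shows where the dimension enters.

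Our starting point is the idea of \cite{BM}. There, genericity comes from the convexity of the minimal action with respect to the potential, as in \cite{Mane96} and \cite{BC}, and irrational slopes are handled through the ordered family of leaves. We use the same two ingredients one derivative higher. At almost every class, $\alpha$ has bounded second differences, both in $c$ and in the potential. The bound in $c$ keeps the leaves a polynomial distance apart (Section \ref{apart}). If there is a gap, some potential pushes all the leaves in the same direction, and the bound in the potential forces them closer than that (Section \ref{gap}). Playing a monotone external field against a boundary cost is an idea from random field models \cite{AW}.

\section{Almost every class is regular}

We write $L[v]$ for $L(x,v,\nabla v)$ and $W[v]$ for $W(x,v)$. We denote by $\langle g\rangle_R$ the average of $g$ over $B(0,R)$, and we set $\M(g)=\limsup_{R\to\infty}\langle g\rangle_R$.

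\begin{lemma}\label{lower}
If $v$ has slope $\rho$, then $\liminf_R\langle L[v]\rangle_R\ge\beta_L(\rho)$.
\end{lemma}

\proof
Let $u$ be an $(L,\rho)$-minimizer. Since $u-v$ is bounded and Lipschitz, interpolating from $v$ to $u$ in $B(0,R)\setminus B(0,R-1)$ changes the energy by $O(R)$. The claim follows from the minimality of $u$.
\qed

\medskip
It follows that $\beta_{L+f}(\rho)$ is concave in $f$ and $1$-Lipschitz for the sup norm. Hence $\alpha_{L+f}(c)$ is convex and $1$-Lipschitz in $f$. It follows too that, if $s\mapsto\beta_{L+sW}(\rho)$ is differentiable at $0$, its derivative is $\lim_R\langle W[u]\rangle_R$ for every $(L,\rho)$-minimizer $u$.

Let $\W$ be the countable set of rational linear combinations of the $e_m$.

\begin{definition}
A class $c$ is \emph{regular} for $L$ if there are constants $C$ and $C_W$, $W\in\W$, such that
\begin{itemize}
\item $\alpha_L(c+b)+\alpha_L(c-b)-2\alpha_L(c)\le C|b|^2$ for $|b|\le1$;
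\item $\alpha_{L+sW}(c)+\alpha_{L-sW}(c)-2\alpha_L(c)\le C_Ws^2$ for $s\in\R$ and $W\in\W$.
\end{itemize}
\end{definition}

\begin{proposition}\label{ae}
If $f$ is a random potential, then almost surely almost every class is regular for $L+f$.
\end{proposition}

\proof
Both conditions define Borel sets of pairs $(f,c)$. For each $f$, the first holds for almost every $c$, by Alexandrov's theorem \cite{EG}.

Fix $c$ and $W$, and condition on the coefficients $\lambda_m$ such that $e_m$ does not appear in $W$. The remaining ones have an absolutely continuous law on a finite dimensional space. On each line of this space parallel to $W$, the function $\alpha_{L+f}(c)$ is convex and Lipschitz, so it satisfies the second condition at almost every point. We conclude by Fubini's theorem.
\qed

\begin{lemma}\label{quadratic}
Let $c$ be regular for $L$, and let $\rho=\alpha'(c)$. Then
\begin{itemize}
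\item there is $C$ such that, for $\rho'$ near $\rho$,
\begin{equation}\label{stiff}
\beta(\rho')\ge\beta(\rho)+c\cdot(\rho'-\rho)+C^{-1}|\rho'-\rho|^2 ;
\end{equation}
\item if $W\in\W$, $u$ is an $(L,\rho)$-minimizer and $v$ has slope $\rho$, then
\begin{equation}\label{response}
\M(W[v]-W[u])\le 2\sqrt{C_W}\,\big(\M(L[v])-\beta(\rho)\big)^{1/2}.
\end{equation}
\end{itemize}
\end{lemma}

\proof
By convexity and regularity, $\alpha(c+b)\le\alpha(c)+\rho\cdot b+C|b|^2$ for $|b|\le1$. This gives (\ref{stiff}) by duality.

In the same way, there is a number $w$ such that $\alpha_{L+sW}(c)\le\alpha_L(c)-ws+C_Ws^2$ for all $s$. By Lemma \ref{lower},
\[
\liminf_R\langle L[v]+sW[v]\rangle_R\ge c\cdot\rho-\alpha_{L+sW}(c)\ge\beta(\rho)+ws-C_Ws^2 .
\]
Taking $v=u$ and $s$ small of either sign, we see that $\langle W[u]\rangle_R\to w$. For general $v$, we optimize over $s<0$ and obtain (\ref{response}).
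\qed

\begin{lemma}\label{probe}
Let $Z\subset\T^3$ be an open set meeting every vertical circle $\{x\}\times\T$. Then some $W\in\W$ satisfies $\partial_uW\ge1$ outside $Z$.
\end{lemma}

\proof
A partition of unity in $x$ gives a smooth $g\ge0$, supported in $Z$, whose integral over each vertical circle is $1$. The function $\int_0^u(2-2g(x,z))\,dz$ is periodic, and its $u$-derivative is $2$ outside $Z$. We approximate it in $C^1$ by an element of $\W$.
\qed

\section{The phase of a leaf}\label{phase}

Let $\rho\notin\Q^2$. Take $p\in\Z^2$ and $q\ge1$ with $\gcd(p_1,p_2,q)=1$, and set
\[
\xi=q\rho-p,\qquad \Gamma=\{k\in\Z^2\ \colon\ k\cdot p\in q\Z\}.
\]
The lattice $\Gamma$ has index $q$. When $\xi$ is small, a leaf looks locally like a $\Gamma$-periodic surface whose shape varies slowly in the direction of $\xi$.

To make this precise, we call $q\theta+\xi\cdot x$ the \emph{phase} of $u_\theta$ at $x$. We denote by $G(x,\phi)$ and $P(x,\phi)$ the value and the gradient at $x$ of the leaf whose phase at $x$ is $\phi$. Then $G$ is increasing in $\phi$, and (\ref{equivariance}) becomes
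\begin{equation}\label{G}
G(x+k,\phi)+j=G(x,\phi+k\cdot p+jq),\qquad P(x+k,\phi)=P(x,\phi+k\cdot p+jq).
\end{equation}
We define
\[
Y(\phi)=\sum_{m=0}^{q-1}\int_{[0,1]^2}G(x,\phi+m)\,dx,
\]
\[
A(\phi)=\frac1q\sum_{m=0}^{q-1}\int_{[0,1]^2}L\big(x,G(x,\phi+m),P(x,\phi+m)\big)\,dx .
\]
The function $Y$ is increasing, $Y(\phi+1)=Y(\phi)+1$, and $A$ is $1$-periodic. We shall need three observations.

\medskip\noindent{\bf Observation 1.} By (\ref{G}), the function $H=G(\cdot,\phi_2)-G(\cdot,\phi_1)$ is $\Gamma$-periodic. Since $k\cdot p$ runs through all residues modulo $q$ as $k$ runs through $\Z^2/\Gamma$, we have
\[
\int_{\R^2/\Gamma}H=Y(\phi_2)-Y(\phi_1).
\]

\noindent{\bf Observation 2.} Suppose that the phases at $x$ of two leaves $u\le u'$ lie in $[\phi_1+|\xi|,\phi_2-|\xi|]$. Then $u'-u\le H$ on $B(x,1)$. By (\ref{Harnack}), at the point $x$,
\begin{equation}\label{sup}
u'-u+|\nabla u'-\nabla u|\le C\int_{B(x,1)}H\le C\,(Y(\phi_2)-Y(\phi_1)).
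\end{equation}
The last constant does not depend on $\Gamma$, because $\Gamma\subset\Z^2$.

\medskip\noindent{\bf Observation 3.} Let $J$ be an interval of length at most $1$, and let $E=J+\Z$. Changing variables from $\theta$ to $\phi$ and using (\ref{G}), we see that the functions
\[
\int_0^11_E(q\theta+\xi\cdot x)\,L[u_\theta](x)\,d\theta,\qquad
\int_0^11_E(q\theta+\xi\cdot x)\,(u_{\theta+\sigma/q}-u_\theta)(x)\,d\theta
\]
are $\Z^2$-periodic in $x$. Their respective means are
\[
\int_JA(\phi)\,d\phi,\qquad \frac1q\int_J\big(Y(\phi+\sigma)-Y(\phi)\big)\,d\phi .
\]
In particular, $\beta(\rho)=\int_0^1A$.

\medskip
In the next two sections, constants may depend on $L$, on $c$ and on the gap under consideration. They never depend on $(p,q)$, nor on $\phi_1,\phi_2,\sigma,\theta$.

\section{Regularity keeps the leaves apart}\label{apart}

If $Y$ were almost constant on an interval, the leaves would be almost periodic in wide strips. Stretching or shortening these strips would change the slope at almost no cost, contradicting (\ref{stiff}).

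\begin{proposition}\label{tilt}
Let $c$ be regular, with $\rho=\alpha'(c)\notin\Q^2$. If $|\xi|$ is small enough, then
\[
Y(5/8)-Y(3/8)\ge C^{-1}|\xi|^2q^{-2}.
\]
\end{proposition}

\proof
Let $y$ be the left hand side, and let $\kappa=\pm1/16$. For $\theta\in\R$, consider the function which, for each $m\in\Z$, equals $u_{\theta+m\kappa/q}$ on the strip where this leaf has its phase in
\[
[m-\tfrac12+\kappa,\ m+\tfrac12).
\]
These strips tile the plane, and have width $(1-\kappa)/|\xi|$. On the line between two consecutive strips, the two leaves involved have phases $m+\frac12$ and $m+\frac12+\kappa$. We interpolate linearly between them in a band of width $1$ around this line. By (\ref{sup}), this changes the energy density by at most $Cy$.

The resulting function $v_\theta$ has slope
\[
\rho_\kappa=\rho+\frac{\kappa}{1-\kappa}\,\frac{\xi}{q}.
\]
Fix $x$ and let $\theta$ run through $[0,1-\kappa]$. The phase of the leaf used at $x$ then runs once, modulo $q$, through $q$ consecutive intervals of the above form. We apply Lemma \ref{lower} to $v_\theta$ and average over $\theta$. By Fatou's lemma and Observation 3,
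\[
(1-\kappa)\beta(\rho_\kappa)\le\int_{-1/2+\kappa}^{1/2}A+Cy=\beta(\rho)-\int_{1/2}^{1/2+\kappa}A+Cy .
\]
By (\ref{sup}) again, $|A(\phi)-A(1/2)|\le Cy$ when $|\phi-1/2|\le1/16$. Adding the inequalities for the two values of $\kappa$ therefore gives
\[
(1-\kappa)\beta(\rho_\kappa)+(1+\kappa)\beta(\rho_{-\kappa})\le2\beta(\rho)+Cy .
\]
Since $(1-\kappa)\rho_\kappa+(1+\kappa)\rho_{-\kappa}=2\rho$, inequality (\ref{stiff}) bounds the left hand side from below by $2\beta(\rho)+C^{-1}|\xi|^2q^{-2}$.
\qed

\section{A gap pushes the leaves together}\label{gap}

The aim of this section is the following statement, which involves no genericity.

\begin{theorem}\label{nogap}
If $c$ is regular for $L$ and $\rho=\alpha'(c)\notin\Q^2$, then the leaves of slope $\rho$ have no gap.
\end{theorem}

We argue by contradiction. After shifting $\theta$, we may assume that $u_{0+}=\lim_{\theta\downarrow0}u_\theta$ differs from $u_0$. Then $u_{0+}>u_0$ everywhere, by (\ref{Harnack}). Let $Z$ be the projection to $\T^3$ of
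\[
\{(x,z)\ \colon\ |x|<2,\ u_0(x)<z<u_{0+}(x)\},
\]
and let $W$ be given by Lemma \ref{probe}.

Suppose that the vertical segment from $G(x,\phi)$ to $G(x,\phi')$ meets the set just displayed. Then $\phi\le\xi\cdot x\le\phi'$, with $|x|<2$. By (\ref{G}), a segment whose projection meets $Z$ must therefore contain a phase within $2|\xi|$ of an integer. Consequently, for $|\xi|<1/16$,
\begin{equation}\label{monotone}
\partial_uW(x,z)\ge1\quad\hbox{if}\quad G(x,m+\tfrac18)\le z\le G(x,m+\tfrac78),\quad m\in\Z .
\end{equation}

We take $(p,q)$ along the sequence of Lemma \ref{arithmetic} in the appendix. Thus $\xi\to0$, and $\Gamma$ has a basis $k_1,k_2$ making an angle in $[\pi/3,2\pi/3]$. With $h_i=q/|k_i|$, we have
\begin{equation}\label{sizes}
|k_i|\le3/|\xi|,\qquad h_2\le h_1\le2/|\xi|,\qquad q\le9/|\xi|^2 .
\end{equation}
There are two cases.
\begin{itemize}
\item In the first, $h_2\to\infty$. We set $h=h_2$, and the index $i$ below takes the values $1$ and $2$.
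\item In the second, $k_1\cdot\xi=0$ and $h_1\to\infty$. We set $h=h_1$, and $i$ only takes the value $1$.
\end{itemize}

\begin{proposition}\label{slide}
Let
\begin{itemize}
\item $q$ be large enough
\item $[\phi_1,\phi_2]\subset[1/8,7/8]$ and $y=Y(\phi_2)-Y(\phi_1)$
\item $0<\sigma<(\phi_2-\phi_1)/6$.
\end{itemize}
Then
\[
Y(\phi_2-3\sigma)-Y(\phi_1+3\sigma)\le C\sigma^{-3}\,y\,\Big((y/h)^{\gamma/8}+|\xi|^{1/2}\Big).
\]
\end{proposition}

\proof
The left hand side is at most $y$, so we may assume $\sigma\ge10|\xi|$. Fix $\theta$ and set
\[
u=u_\theta,\qquad \eta=u_{\theta+\sigma/q}-u_\theta .
\]
For $m\in\Z$, let $S_m^0\subset S_m$ be the strips where the phase of $u$ lies, respectively, in
\[
m+[\phi_1+2\sigma,\phi_2-3\sigma]\qquad\hbox{and}\qquad m+[\phi_1+\sigma,\phi_2-2\sigma].
\]
We shall raise $u$ by $\eta$ on each $S_m^0$, and leave it unchanged outside the $S_m$. The difficulty is that $\eta$ may be very unevenly distributed, so the place where we pass from one leaf to the other has to be chosen with care.

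Let $H_m=G(\cdot,m+\phi_2)-G(\cdot,m+\phi_1)$ and $\tilde H_m(x)=\int_{B(x,1)}H_m$. By Observations 1 and 2, $H_m$ is $\Gamma$-periodic with total mass $y$, and
\begin{equation}\label{dominate}
\eta\le C\tilde H_m\quad\hbox{on }S_m .
\end{equation}
We set $z=y/h$, which lies in $(0,1]$, and we define two integers:
\[
D=\Big\lfloor\frac{\sigma}{5|\xi|}\Big\rfloor\ge\frac{\sigma}{10|\xi|},\qquad
\ell=\min\big(D,\lceil z^{-\gamma/4}\rceil\big).
\]

\noindent{\bf Step 1: cheap bands.} Fix $m$ and $i$, and let $r_i(x)$ be the signed distance from $x$ to the line $\R k_i$. For $r\in\Z$, let $a_r$ be the integral of $H_m$ over one $k_i$-period of the band $\{r-1\le r_i<r+2\}$. On the band $\{r\le r_i<r+1\}$ we have $\tilde H_m\le Ca_r$, and the integral of $\tilde H_m$ over one period of this band is at most $Ca_r$. Hence, for $s\in[1,3]$, the integral of $\tilde H_m^s$ over one period is at most $Ca_r^s$.

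One period of a band of width $h_i$ is a fundamental domain for $\Gamma$, and $h_i\le20D/\sigma$ by (\ref{sizes}). So, for every $b\in\Z$,
\[
\sum_{bD\le r<(b+1)D}a_r\le3y\Big(\frac{D+2}{h_i}+1\Big)\le CD\,\bar a_i,
\qquad\hbox{where}\quad\bar a_i=\frac{y}{\sigma h_i}.
\]
The interval $[bD,(b+1)D)$ contains at least $D/2\ell$ disjoint blocks of $\ell$ consecutive integers. We choose a block on which the sum of the $a_r$ is at most $C\ell\bar a_i$. At least half of its elements satisfy $a_r\le2C\bar a_i$.

Let $\chi_{i,b}\colon\R\to[0,1]$ be the continuous function which rises from $0$ to $1$ at constant speed on the intervals $[r,r+1]$ given by these elements, and is locally constant elsewhere. Then $\chi_{i,b}'\le2/\ell$. Consider the function
\[
g_{m,i}=\sum_b\Big(\tilde H_m^2\,\chi'_{i,b}(r_i)^2+\tilde H_m^{2+\gamma}\,1_{\{0<\chi_{i,b}(r_i)<1\}}\Big).
\]
Its integral over one $k_i$-period of any band $\{bD\le r_i<(b+1)D\}$ is at most
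\begin{equation}\label{band}
E_i:=C\Big(\frac{\bar a_i^2}{\ell}+(\ell\bar a_i)^{2+\gamma}\Big)
\le C\bar a_i^2\Big(\frac1\ell+\frac{\ell^3z^\gamma}{\sigma}\Big)
\le\frac{C\bar a_i^2}{\sigma}\big(z^{\gamma/4}+|\xi|\big).
\end{equation}

\noindent{\bf Step 2: the cutoff.} For each $i$, the functions $\psi_{i,b}=(\chi_{i,b}-\chi_{i,b+1})\circ r_i$ form a partition of unity.

In the first case we use the products $\psi_{1,b}\psi_{2,b'}$, whose supports have diameter at most $5D$. In the second case we use the $\psi_{1,b}$ alone, whose supports are bands of width at most $2D$ parallel to $S_m$. In both cases, the phase of $u$ varies by at most $\sigma$ on each support.

Let $t_m$ be the sum of those elements of the partition whose support meets $S_m^0$. Then $t_m=1$ on $S_m^0$ and $t_m=0$ outside $S_m$. Moreover, $|\nabla t_m|\le2\sum_{i,b}\chi_{i,b}'(r_i)$, and $t_m$ equals $0$ or $1$ wherever all the $\chi_{i,b}(r_i)$ do.

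We set $t=\sum_mt_m$. This function takes values in $[0,1]$, and $|\nabla t|\le8$. By (\ref{dominate}), almost everywhere,
\begin{equation}\label{density}
\eta^2|\nabla t|^2+\eta^{2+\gamma}1_{\{0<t<1\}}\le C\sum_{m,i}1_{S_m}\,g_{m,i}.
\end{equation}

\noindent{\bf Step 3: the cost.} For given $i$, the periods of the bands $\{bD\le r_i<(b+1)D\}$ tile the plane by rectangles of area $D|k_i|$. By (\ref{sizes}), their diameter is at most $4/|\xi|$. Those which meet $S_m$ thus lie in the strip where the phase of $u$ belongs to $[m-4,m+5]$. These enlarged strips have bounded overlap, so
\[
\M\Big(\sum_m1_{S_m}\,g_{m,i}\Big)\le\frac{CE_i}{D|k_i|}.
\]
Recalling that $h_i=q/|k_i|$, we also have
\begin{equation}\label{dimension}
\frac{\bar a_i^2}{D|k_i|}\le\frac{10\,y^2}{\sigma^3q^2}\,|k_i|\,|\xi|\le\frac{30\,y^2}{\sigma^3q^2}.
\end{equation}
Let $v=u+t\eta$. Lemma \ref{gluing} in the appendix, together with (\ref{band}), (\ref{density}) and (\ref{dimension}), gives
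\[
\M(L[v])-\beta(\rho)\le e:=\frac{Cy^2}{\sigma^4q^2}\big(z^{\gamma/4}+|\xi|\big).
\]

\noindent{\bf End of the proof.} By (\ref{monotone}), $W[v]-W[u]\ge t\eta$. Therefore (\ref{response}) yields
\[
\M\Big(\eta\sum_m1_{S_m^0}\Big)\le C\sqrt e .
\]
This holds for every $\theta$. We integrate over $\theta\in[0,1]$, using Fatou's lemma for the upper limit of bounded functions, and Observation 3:
\[
C\sqrt e\ \ge\ \frac1q\int_{\phi_1+2\sigma}^{\phi_2-3\sigma}\big(Y(\phi+\sigma)-Y(\phi)\big)\,d\phi
\ \ge\ \frac\sigma q\big(Y(\phi_2-3\sigma)-Y(\phi_1+3\sigma)\big).
\]
This is the required inequality.
\qed

\medskip\noindent{\it Proof of Theorem \ref{nogap}.}
Let $I_0=[1/8,7/8]$ and $\sigma_n=2^{-n}/24$. We obtain $I_{n+1}$ by removing a length $3\sigma_n$ from each end of $I_n$. All these intervals contain $[3/8,5/8]$.

Let $z_n$ be the increment of $Y$ over $I_n$, divided by $h$. Then $z_0\le1/h$. By Proposition \ref{tilt} and (\ref{sizes}),
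\begin{equation}\label{floor}
z_n\ge C^{-1}|\xi|^7\qquad\forall n .
\end{equation}
In particular $|\xi|^{1/2}\le Cz_n^{1/14}$. Setting $\nu=\min(\gamma/8,1/14)$, we deduce from Proposition \ref{slide} that
\[
z_{n+1}\le C_1\,8^n\,z_n^{1+\nu},
\]
where $C_1$ does not depend on $q$.

Since $h\to\infty$, we can fix $q$ so large that $C_1z_0^\nu\le8^{-1/\nu}$. By induction, $z_n\le8^{-n/\nu}z_0$. Thus $z_n\to0$, which contradicts (\ref{floor}).
\qed

\medskip\noindent{\bf Remark.} The dimension is used in (\ref{dimension}). In $d$ variables, $|k_i|$ is replaced by the area of a face of the period cell, and its product with $|\xi|$ is typically of order $|\xi|^{2-d}$. For $d=2$ this factor is bounded, and the gain in (\ref{band}), which comes from spreading the transition over $\ell$ bands, is enough to conclude.

\section{Stability of the flats with rational slope}

This section is only needed for the second point of Theorem \ref{main}. Here $\rho=p/q$ is rational, written in lowest terms, and $\Gamma$ is defined as before. For a function $\psi$ we write $[\psi]=(\psi,\nabla\psi)$. If $u$ is a periodic minimizer, $B_u$ denotes the Hessian of $L$ in the variables $(u,p)$, evaluated along $u$.

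\begin{lemma}\label{nondegenerate}
Suppose that $D_\rho$ contains a regular class. Then the periodic $(L,\rho)$-minimizer $u$ is unique up to integer translations, and there is $\mu>0$ such that
\begin{equation}\label{coercive}
\int_{\R^2}B_u([\psi],[\psi])\ge\mu\|\psi\|_{H^1}^2\qquad\forall\psi\in H^1(\R^2).
\end{equation}
\end{lemma}

\proof
By (\ref{response}), applied to $W$ and $-W$, two periodic minimizers give the same mean to every $W\in\W$. They thus define the same measure on $\T^3$, and their graphs have the same projection. This proves uniqueness.

Let $\mu_0$ be the lowest eigenvalue of the second variation on $\Gamma$-periodic functions. By Lemma \ref{lower}, $\mu_0\ge0$. By standard elliptic theory \cite{GT}, it has a positive eigenfunction $\psi_0$ of class $C^1$.

Suppose $\mu_0=0$. Then $\M(L[u+s\psi_0])-\beta(\rho)=o(s^2)$. Apply Lemma \ref{probe} to the complement of the graph of $u$ in $\T^3$. The resulting $W$ satisfies $\M(W[u+s\psi_0]-W[u])\ge s/C$ for small $s>0$, which contradicts (\ref{response}).

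So $\mu_0>0$. Identity (\ref{Jacobi}) in the appendix, with $\eta=\psi_0$ and $s=t=\psi/\psi_0$, bounds the left hand side of (\ref{coercive}) from below by $\mu_0\int\psi^2$. Together with (H3), this gives (\ref{coercive}).
\qed

\begin{proposition}\label{stable}
Suppose that $D_\rho$ contains a regular class, and let $c$ be an interior point of $D_\rho$. Then $\alpha_{L+f}'(c)=\rho$ for every potential $f$ which is small enough in $C^{2,\gamma}$.
\end{proposition}

\proof
Let $f$ be small and let $\rho'\notin\Q^2$ be close to $\rho$. We apply Section \ref{phase} to $L+f$ and $\rho'$, so that $\xi=q(\rho'-\rho)$. Let $v$ be a leaf of slope $\rho'$, and let $u^f$ be a periodic $(L+f,\rho)$-minimizer. We claim that, for $W\in C^1(\T^3)$,
\begin{equation}\label{Lipschitz}
\limsup_R\big|\langle W[v]-W[u^f]\rangle_R\big|\le C\|W\|_{C^1}|\xi| ,
\end{equation}
where $C$ does not depend on $f$, $\rho'$ or $W$.

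\medskip\noindent{\bf Observation 1.} Given $N$, call a phase $\phi$ \emph{quiet} if
\[
Y(\phi+N|\xi|)-Y(\phi-N|\xi|)\le1/N .
\]
For every $\varepsilon>0$ there is $N$ with the following property. If $\|f\|_{C^{2,\gamma}}\le1/N$, $|\xi|\le N^{-2}$, and the phase of $v$ at $x_0$ is quiet, then $v$ is $\varepsilon$-close in $C^1(B(x_0,1))$ to an integer translate of $u$.

Otherwise, let $N\to\infty$ along counterexamples, translated so that $x_0$ and $v(x_0)$ stay bounded. By Theorem \ref{Moser}, a subsequence converges in $C^1_{loc}$ to an $(L,\rho)$-minimizer. If $k\cdot p+jq=0$, then (\ref{G}) and (\ref{sup}) show that $v(\cdot+k)+j-v$ tends to $0$ locally. The limit is therefore periodic, hence a translate of $u$, which is a contradiction.

The same compactness argument shows that $u^f$ is $C^1$-close to a translate of $u$.

\medskip\noindent{\bf Observation 2.} Fix a small $\varepsilon$ and the corresponding $N$. Since $Y$ increases by $1$ per period, the phases which are not quiet are covered, modulo $1$, by at most $N$ intervals of length $4N|\xi|$. They correspond to strips of width $4N$, with at most $N$ strips per width $1/|\xi|$.

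The translates of $u$ are uniformly separated. So, on each complementary strip, $v$ stays $2\varepsilon$-close to a single translate $\tilde u$ of $u^f$. There $\eta=v-\tilde u$ satisfies $\int\tilde B([\eta],[\psi])=0$ for all test functions $\psi$, where $\tilde B$ is an average of Hessians and is uniformly close to a translate of $B_u$.

For $\varepsilon$ small and $N$ large, $\tilde B$ still satisfies (\ref{coercive}) on the strip, with $\mu/2$ in place of $\mu$. By (\ref{Jacobi}), every cutoff $t$ with compact support in the strip satisfies $\int t^2\eta^2\le C\int\eta^2|\nabla t|^2$. Thus
\[
\int_{B(x,r)}\eta^2\le C\int_{B(x,r+1)\setminus B(x,r)}\eta^2
\]
as long as $B(x,r+1)$ lies in the strip. Iterating, we find that $\int_{B(x,1)}\eta^2$ decays exponentially with the distance from $x$ to the boundary of the strip.

Consequently, replacing $W[v]$ by $W[\tilde u]$ in such a strip causes an error of at most $C\|W\|_{C^1}$ per unit length. So does replacing the periodic function $W[\tilde u]$ by its mean, which is the mean of $W[u^f]$. The strips of width $4N$ contribute errors of the same order. There are $O(|\xi|)$ strips per unit width, and (\ref{Lipschitz}) follows.

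\medskip\noindent{\bf End of the proof.} We apply (\ref{Lipschitz}) to the Lagrangians $L+sf$, $0\le s\le1$, with $W=f$. By the remark following Lemma \ref{lower}, it bounds the derivative of the Lipschitz function $s\mapsto\beta_{L+sf}(\rho')-\beta_{L+sf}(\rho)$ almost everywhere. If $B(c,r)\subset D_\rho$, we get
\begin{align*}
\beta_{L+f}(\rho')-\beta_{L+f}(\rho)&\ge\beta_L(\rho')-\beta_L(\rho)-C\|f\|_{C^1}|\rho'-\rho|\\
&\ge c\cdot(\rho'-\rho)+(r-C\|f\|_{C^1})|\rho'-\rho| .
\end{align*}
By continuity this holds for all $\rho'$ near $\rho$. If $C\|f\|_{C^1}\le r$, convexity gives $c\in\partial\beta_{L+f}(\rho)$.
\qed

\section{Proof of the main theorem}

Let us call a potential $f$ \emph{good} if almost every class is regular for $L+f$.

\medskip\noindent{\bf First point.} By Proposition \ref{ae}, a random potential is almost surely good. If $f$ is good, Theorem \ref{nogap} shows that, for almost every $c$, either $\alpha_{L+f}'(c)$ is rational or the leaves of this slope foliate $\R^3$. So the staircase of $L+f$ is complete.

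\medskip\noindent{\bf Second point.} Good potentials are dense in $C^\infty(\T^3)$. Indeed, Proposition \ref{ae} applies to $L+f_0$ for any $f_0$, with a random potential taking its values in any given neighborhood of zero.

Next, the set of pairs $(f,c)$ such that $\alpha'_{L+f}(c)$ is foliated for $L+f$ is closed. To see this, note that $\alpha'_{L+f}(c)$ is continuous in $(f,c)$, because the $\alpha_{L+f}$ are convex, $C^1$, and depend continuously on $f$. Given foliations along a convergent sequence of pairs, we label each graph by its height above $x=0$. By Theorem \ref{Moser}, a subsequence converges to an ordered, $\Z^3$-invariant family of minimizers which covers $\R^3$. By (\ref{Harnack}), distinct graphs of this family are disjoint.

Let $K\subset\R^2$ be a closed square with rational vertices. By the above, the set $\mathcal U_K$ of those $f\in C^\infty(\T^3)$ for which no class of $K$ has a foliated slope is open. Define
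\[
m_K(f)=\big|\{c\in K\ \colon\ \alpha'_{L+f}(c)\notin\Q^2\}\big| .
\]

Let $f\in\mathcal U_K$ be good, so that $m_K(f)=0$. Almost every $c\in K$ is then interior to a flat of rational slope, and this flat contains a regular class. By Proposition \ref{stable}, such a $c$ keeps its slope under small perturbations of $f$. By dominated convergence, $m_K(f')\to0$ as $f'\to f$.

Hence, for every $n$, the set $\{m_K<1/n\}$ contains an open dense subset of $\mathcal U_K$. It follows that $\{f\in\mathcal U_K\ \colon\ m_K(f)>0\}$ is meagre.

Finally, let $f$ lie outside the union of these countably many meagre sets. Every class whose slope is not foliated belongs to a square $K$ with $f\in\mathcal U_K$, and for such a square $m_K(f)=0$. So the staircase of $L+f$ is complete.
\qed

\appendix

\section{A bit of arithmetic}

The next lemma is a standard property of best simultaneous approximations; see \cite{Chevallier}.

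\begin{lemma}\label{arithmetic}
Let $\rho\in\R^2\setminus\Q^2$. There is a sequence of pairs $(p,q)$, with $\gcd(p_1,p_2,q)=1$, $q\to\infty$ and $\xi=q\rho-p\to0$, such that
\begin{itemize}
\item $\Gamma$ has a basis $k_1,k_2$ making an angle in $[\pi/3,2\pi/3]$ and satisfying (\ref{sizes})
\item either $h_2\to\infty$, or $h_1\to\infty$ and $k_1\cdot\xi=0$ along the sequence.
\end{itemize}
\end{lemma}

\proof
Let $\|\cdot\|$ denote the Euclidean distance to $\Z^2$. We take the integers $q$ such that $\|q\rho\|<\|q'\rho\|$ for all $0<q'<q$, and we let $p$ be a lattice point nearest to $q\rho$. There are infinitely many such $q$, $\xi$ tends to $0$, and minimality gives $\gcd(p_1,p_2,q)=1$.

The dual lattice of $\Gamma$ is $\Z^2+\Z\,p/q$. Each of its nonzero elements can be written $\omega=q'p/q-p'$, with $p'\in\Z^2$ and $|q'|\le q/2$. If $q'=0$, then $|\omega|\ge1$. Otherwise
\[
|\omega|\ge\|q'\rho\|-|q'|\,|\xi|/q\ge|\xi|/2 .
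\]
Let $k_1,k_2$ be a reduced basis of $\Gamma$, with $|k_1|\le|k_2|$; its angle lies in $[\pi/3,2\pi/3]$. The vectors of the dual basis have lengths $1/h_1$ and $1/h_2$, so $h_2\le h_1\le2/|\xi|$. Moreover $|k_2|\le2h_1/\sqrt3\le3/|\xi|$ and $q\le|k_1||k_2|$. This proves (\ref{sizes}).

If $|k_1|\to\infty$, then $h_2\ge\sqrt3\,|k_1|/2$ tends to infinity. If not, we may assume that $k_1$ is constant, so that $h_1\to\infty$. In the equality
\[
k_1\cdot\rho=k_1\cdot p/q+k_1\cdot\xi/q ,
\]
the first term on the right is an integer and the second tends to $0$. The second therefore vanishes for large $q$.
\qed

\section{A bit of calculus}

Recall that $[\psi]=(\psi,\nabla\psi)$. Let $B$ be a symmetric bilinear form on $\R\times\R^2$, with restriction $B_{pp}$ to $\R^2$. Leibniz' rule gives Jacobi's identity
\begin{equation}\label{Jacobi}
B([s\eta],[t\eta])=B([\eta],[st\eta])+\eta^2B_{pp}(\nabla s,\nabla t).
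\end{equation}

\begin{lemma}\label{gluing}
Let $u\le u'\le u+1$ be $(L,\rho)$-minimizers, let $\eta=u'-u$, and let $t\colon\R^2\to[0,1]$ satisfy $|\nabla t|\le8$. Then
\[
\M(L[u+t\eta])\le\beta(\rho)+C\,\M\Big(\eta^2|\nabla t|^2+\eta^{2+\gamma}1_{\{0<t<1\}}\Big),
\]
where $C$ depends only on $L$ and $\rho$.
\end{lemma}

\proof
Set
\[
\Delta=L[u+t\eta]+L[u'-t\eta]-L[u]-L[u'],
\]
\[
\Theta=\big(DL[u']-DL[u]\big)\cdot[t(1-t)\eta],
\]
where $D$ is the derivative in the variables $(u,p)$. Both functions vanish almost everywhere on the set where $t\in\{0,1\}$.

Let $B$ be the Hessian $D^2L$ along $u$. By (\ref{Harnack}), the vectors $[\eta]$, $[t\eta]$, $[(1-t)\eta]$ and $[t(1-t)\eta]$ are $O(\eta)$. Since $D^2L$ is H\"older on the relevant compact set, Taylor's formula gives
\[
\Delta=-B([t\eta],[(1-t)\eta])+O(\eta^{2+\gamma}),\qquad
\Theta=B([\eta],[t(1-t)\eta])+O(\eta^{2+\gamma}).
\]
By (\ref{Jacobi}) with $s=1-t$, we obtain
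\[
\Delta+\Theta\le C\eta^2|\nabla t|^2+C\eta^{2+\gamma}1_{\{0<t<1\}} .
\]
We test the Euler--Lagrange equations of $u$ and $u'$ against $t(1-t)\eta$, cut off in a unit neighborhood of $\partial B(0,R)$. This shows that $\langle\Theta\rangle_R\to0$. The averages of $L[u]$ and $L[u']$ tend to $\beta(\rho)$, and $\liminf_R\langle L[u'-t\eta]\rangle_R\ge\beta(\rho)$ by Lemma \ref{lower}. The lemma follows.
\qed

\end{document}
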